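# A filtered Bar-Natan homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift the Bar-Natan complex of a link, together with its quantum filtration, to a filtered CW spectrum. Its associated graded is the Lipshitz–Sarkar Khovanov spectrum, and its filtered homotopy type is a link invariant. This proves two conjectures of Sano. We obtain the same result for Lee's complex, and we deduce stable homotopy and cohomotopy refinements of Rasmussen's invariant.

## 1. Introduction

Let $A_{h,t}=\mathbb Z[X]/(X^2-hX-t)$, with counit $\varepsilon(1)=0$, $\varepsilon(X)=1$. This Frobenius algebra assigns a cochain complex $C_{h,t}(D)$ to an oriented link diagram $D$ with $n=n_++n_-$ crossings. The cases $(h,t)=(0,0),(1,0),(0,1)$ are the complexes of Khovanov, Bar-Natan and Lee. We write $C_{BN}=C_{1,0}$.

A *standard generator* is a state $u\in\{0,1\}^n$ together with a labelling $x$, by $1$ and $X$, of the set $Z_u$ of circles of the resolution. It has homological degree $|u|-n_-$ and quantum degree
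$$q(x)=|u|+\#x^{-1}(1)-\#x^{-1}(X)+n_+-2n_- .$$
The generators with $q\ge j$ span a subcomplex $F^jC_{h,t}(D)$.

### Previous results

Lipshitz and Sarkar [LS14a] constructed spectra $\mathcal X^j_{Kh}(D)$ refining the Khovanov complex. Hu, Kriz and Kriz [HKK] gave a second construction, and Lawson, Lipshitz and Sarkar [LLS20] proved that the two agree. Whether the deformed complexes have such refinements is [LS18, Question 9].

Sano [Sa, Theorems 1 and 2] constructed a CW spectrum $\mathcal X_{BN}(D)$ with cellular cochain complex $C_{BN}(D)$, and showed that it is a wedge of spheres. It carries no quantum filtration, and its homotopy type depends only on linking numbers. He conjectured that the filtration lifts (Conjecture 1), with graded pieces $\mathcal X^j_{Kh}(D)$ (Conjecture 2). He removed the obstructing attaching maps between cells of adjacent dimensions, and he defined a cohomotopy invariant $\bar s$ conditionally on Conjecture 1.

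To my knowledge, this is the best previous result on the problem. The refined $s$-invariants of [LS14b], studied further in [DLS, Ren], use the Bar-Natan complex only algebraically.

### New results

A *filtered spectrum* $Y$ is a functor $j\mapsto F_jY$ from $(\mathbb Z,\le)$ to the $\infty$-category $\mathrm{Sp}$ of spectra. We put $\mathrm{gr}_jY=F_jY/F_{j-1}Y$, and $\otimes$ denotes Day convolution. The shift $Y\{k\}$ is given by $F_j(Y\{k\})=F_{j-k}Y$. For an ordinary spectrum $M$, we let $M\{k\}$ be $M$ in filtration $\ge k$ and zero below.

**Theorem A.** Every oriented link diagram $D$ has a filtered spectrum $\mathcal X(D)$ with the following properties.

1. $\mathcal X(D)$ is a finite CW spectrum with one cell for each standard generator, and its cellular cochain complex is $C_{BN}(D)$. The cells with $q\le j$ form the subcomplex $F_j\mathcal X(D)$.
2. $\mathrm{gr}_j\mathcal X(D)\simeq\mathcal X^j_{Kh}(D)$ for all $j$.
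3. The filtered homotopy type of $\mathcal X(D)$ is a link invariant. A movie of a link cobordism $S$ from $D$ to $D'$ gives a filtered map $f_S\colon F_\bullet\mathcal X(D)\to F_{\bullet-\chi(S)}\mathcal X(D')$. On cohomology it induces, up to sign, the usual map of the reversed movie.
4. $\mathcal X(D\sqcup D')\simeq \mathcal X(D)\otimes\mathcal X(D')$. If $\bar D$ is the mirror of $D$, then $F_j\mathcal X(D)$ is Spanier–Whitehead dual to $\mathcal X(\bar D)/F_{-j-1}\mathcal X(\bar D)$, compatibly in $j$.
5. After forgetting the filtration, there is a cellular homotopy equivalence $\mathcal X(D)\to\mathcal X_{BN}(D)$ inducing the identity of $C_{BN}(D)$.

All quantum degrees of $D$ have the same parity, so the filtration changes in steps of two. Parts 1, 2 and 5 prove Conjectures 1 and 2 as stated in the introduction of [Sa]. Part 4 is a duality of the form predicted by his Conjecture 4.

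**Theorem B.** Let $h,t$ be integers such that $h^2+4t$ is a square. Then parts 1–3 of Theorem A hold with $C_{h,t}$ in place of $C_{BN}$. In particular, Lee's complex has a filtered stable homotopy refinement that is a link invariant.

It follows that the mod $p$ Bar-Natan and Lee spectral sequences are spectral sequences of modules over the Steenrod algebra, since they come from filtered spectra. Theorem C in §8 makes Sano's $\bar s$ unconditional. It also gives a companion slice genus bound that is nonzero on a knot with $s=0$.

I do not prove that $f_S$ is independent of the movie (Sano's Conjecture 3). Nor is the filtration produced by Whitney tricks on Sano's flow category, as he proposes in [Sa, §4].

### Method

The Burnside category construction replaces matrix coefficients by finite sets. This cannot accommodate the signs in $C_{BN}$, so we replace them by spaces. In Bar-Natan's theory a closed surface of genus $g$ has value $1-(-1)^g=\chi(S^{g-1})$. We realize this sphere, up to homotopy, inside the non-negative cone of a quadratic form on the first homology of the surface. Gluing becomes addition of vectors, which is strictly associative.

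For $g=1$ the sphere has two points, and we recover the ladybug matching. The idea of reading that matching from the homology of an embedded torus comes from [HKK]; see also [LLS20]. The spaces assemble into a cube of filtered stable categories, to which we apply topological Hochschild homology.

## 2. A quadratic form

Regard $D$ as a four-valent graph in $S^2$; a crossingless circle counts as one edge. Colour the regions in checkerboard fashion, and orient each edge with black on its left. At each crossing $c$, number the half-edges $1,2,3,4$ counterclockwise so that the $0$-smoothing joins $1$ to $2$ and $3$ to $4$. The two such numberings differ by a half-turn.

Let $W$ be the space of real $1$-cycles of the graph. Its elements are the functions $f$ on edges with $f_1-f_2+f_3-f_4=0$ at each crossing. Put
$$a_c(f)=f_1-f_2,\qquad b_c(f)=f_2-f_3,$$
$$\beta(f,f')=\sum_c a_c(f)\,b_c(f'),\qquad Q(f)=\beta(f,f).$$
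A half-turn negates both $a_c$ and $b_c$, so $\beta$ is well defined. Expanding gives
$$2a_c(f)b_c(f)=f_1^2-f_2^2+f_3^2-f_4^2. \tag{2.1}$$

For states $u\le v$, let $\Sigma_{uv}$ be the saddle cobordism from $Z_u$ to $Z_v$. It deformation retracts to the graph obtained by smoothing the crossings with $u_c=v_c$. Projection to $D$ therefore identifies $H_1(\Sigma_{uv};\mathbb R)$ with
$$W_{uv}=\{f\in W:\ a_c(f)=0\text{ if }v_c=0,\quad b_c(f)=0\text{ if }u_c=1\}.$$
For $u\le w\le v$ we have $\Sigma_{uv}=\Sigma_{uw}\cup\Sigma_{wv}$, and the induced maps on homology are the inclusions $W_{uw},W_{wv}\subset W_{uv}$.

Write $W_{uv}=\bigoplus_CW(C)$, where $C$ runs over the components of $\Sigma_{uv}$. We call the boundary circles of $C$ its *ends*. Let $\mathbf 1_z$ be the indicator function of the edges of a circle $z$. Orient $\Sigma_{uv}$ so that an end $z$ has homology class $\partial z=\mathbf 1_z$ if $z\in Z_v$, and $\partial z=-\mathbf 1_z$ if $z\in Z_u$. Let $R(C)\subset W(C)$ be the span of the classes of the ends of $C$.

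**Lemma 2.1.**

(a) The form $\beta$ is symmetric.

(b) $W_{uw}$ and $W_{wv}$ are orthogonal. So are the summands $W(C)$ of $W_{uv}$.

(c) The radical of $\beta$ on $W(C)$ is $R(C)$. On $W(C)/R(C)$ the form has signature $(g,g)$, where $g$ is the genus of $C$.

*Proof.* (a) Put $\sigma_c=1$ if the corner between half-edges $1$ and $2$ is black, and $\sigma_c=-1$ otherwise. Let $\omega(f,f')=\sum_c\sigma_ca_c(f)b_c(f')$. By (2.1), an edge $e$ contributes $f(e)^2$ to $2\omega(f,f)$ at its tail and $-f(e)^2$ at its head. So $\omega$ is skew.

Every cycle bounds in $S^2$. Hence $W=W^{\rm b}+W^{\rm w}$, where the summands are spanned by the boundaries of the black and white regions. If $\sigma_c=1$, then $a_c$ vanishes on $W^{\rm b}$ and $b_c$ vanishes on $W^{\rm w}$. If $\sigma_c=-1$, the colours are exchanged. Thus $\beta$ vanishes on $W^{\rm b}\times W^{\rm b}$ and on $W^{\rm w}\times W^{\rm w}$. For $f\in W^{\rm b}$ and $f'\in W^{\rm w}$,
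$$\beta(f,f')=-\omega(f,f')=\omega(f',f)=\beta(f',f).$$

(b) In both cases every term $a_c(f)b_c(f')$ vanishes.

(c) Smooth the crossings with $u_c=v_c$ and discard the other components. We may then assume that $D$ is connected, $u=(0,\dots,0)$, $v=(1,\dots,1)$ and $W(C)=W$. This space has dimension $n+1$.

The maps $a,b\colon W\to\mathbb R^n$ have kernels $W_{uu}$ and $W_{vv}$, which meet in the constant functions. So $\dim a(W_{vv})=|Z_v|-1$ and $\dim b(W)=n+1-|Z_v|$. By (a), these two subspaces of $\mathbb R^n$ are orthogonal, so they are orthogonal complements. Hence $f$ is in the radical exactly when $a(f)\in a(W_{vv})$, that is, when $f\in W_{uu}+W_{vv}=R(C)$.

The quotient is nondegenerate of dimension $2g$. It is the sum of two isotropic subspaces, the images of $W^{\rm b}$ and $W^{\rm w}$. So its signature is $(g,g)$. ∎

## 3. A topological category of generators

Let $C$ be any compact connected oriented surface with nonempty boundary. A *potential* of $\gamma\in H_1(C;\mathbb R)$ is a real function $p$ on the ends with $\gamma=\sum_zp(z)\partial z$. If it exists, it is unique up to an additive constant.

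For a set $O$ of ends, call $\gamma$ *$O$-good* if it has no potential that attains its minimum at an end in $O$. The $O$-good classes form an open set, which shrinks as $O$ grows. If $O$ contains every end, then $\gamma$ is $O$-good exactly when it has no potential.

For a component $C$ of $\Sigma_{uv}$, put
$$N_C=\{f\in W(C):Q(f)\ge0\},\qquad U_C(O)=\{f\in N_C: f\text{ is $O$-good}\}.$$
Elements of $O$ that are not ends of $C$ are ignored.

**Lemma 3.1.** Let $N$ be a cone in a finite-dimensional vector space, invariant under translation by a line $\mathbb R\ell$ and containing $0$. Let $U\subset N$ be open. Suppose that $U+s\ell\subset U$ for $s\ge0$, and that each $\xi\in N$ satisfies $\xi+s\ell\in U$ for large $s$. Then $U$ is weakly contractible.

*Proof.* A sphere in $U$ bounds a disc in $N$. By compactness, a large translation moves the whole disc into $U$. The sphere stays in $U$ during the translation. ∎

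If $C$ has an end $z\notin O$, the lemma applies to $U_C(O)$ with $\ell=-\partial z$. Indeed, this translation preserves $Q$ and the existence of a potential, and it lowers $p(z)$.

If all ends are in $O$, then $U_C(O)=N_C\setminus R(C)$. Choose an orthogonal splitting $W(C)=R(C)\oplus W^+\oplus W^-$ with $\pm Q$ positive definite on $W^\pm$. Scaling the other two coordinates to zero deformation retracts $U_C(O)$ onto $W^+\setminus0$. Therefore
$$U_C(O)\simeq\begin{cases}\text{a point}&\text{if some end of $C$ is not in $O$},\\ S^{g(C)-1}&\text{otherwise},\end{cases}\tag{3.1}$$
where $S^{-1}=\varnothing$.

Let $P_u=\{X<1\}^{Z_u}$ be the poset of standard generators over $u$. For $u\le v$, $x\in P_u$ and $y\in P_v$, define
$$O(x,y)=\{z\in Z_u:x(z)=1\}\sqcup\{z\in Z_v:y(z)=X\},$$
$$E(x,y)=\prod_{C\subset\Sigma_{uv}}U_C(O(x,y))\ \subset\ W_{uv}.$$
If $u=v$, this set is empty unless $x\le y$, and then it is a product of lines and open half-lines. In that case we add the point $0$ to $E(x,y)$, with the subspace topology; the space remains contractible. If $u\not\le v$, put $E(x,y)=\varnothing$.

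Let $d(C)$ be the number of ends of $C$ not in $O(x,y)$. Since $|v|-|u|=-\chi(\Sigma_{uv})$,
$$q(y)-q(x)=2\sum_C\big(g(C)+d(C)-1\big).\tag{3.2}$$
By (3.1), $E(x,y)$ is nonempty exactly when all the summands are non-negative. In particular,
$$E(x,y)\ne\varnothing\ \Longrightarrow\ q(x)\le q(y).\tag{3.3}$$

**Proposition 3.2.** Let $u\le w\le v$, $x\in P_u$ and $x'\in P_v$. Addition in $W$ maps $E(x,y)\times E(y,x')$ into $E(x,x')$ for every $y\in P_w$. If $u<w<v$, the induced map from the homotopy coend
$$\int^{y\in P_w}E(x,y)\times E(y,x')\longrightarrow E(x,x')$$
is a weak equivalence. Here $P_w$ acts on the two factors by inclusions.

*Proof.* Adding one of the adjoined points $0$ causes no difficulty, because $U_C(O)$ shrinks as $O$ grows. We ignore these points below.

Call the components of $\Sigma_{uw}\sqcup\Sigma_{wv}$ *pieces*. Each $z\in Z_w$ has a copy $z'$ in $\Sigma_{uw}$ and a copy $z''$ in $\Sigma_{wv}$. We glue these pairs one at a time. For a component $C$ of a partially glued surface, with pieces $C_i$, put
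$$\widetilde N_C=\prod_iN_{C_i},\qquad \widetilde U_C(O)=\Big\{\xi\in\widetilde N_C:\ \sum_i\xi_i\in H_1(C;\mathbb R)\text{ is $O$-good}\Big\}.$$
A potential of $\xi$ means a potential of this sum. By Lemma 3.1, $\widetilde U_C(O)$ is weakly contractible whenever $C$ has an end outside $O$.

*Step 1: one gluing.* Suppose $z'$ and $z''$ lie on components $C'$ and $C''$, possibly equal, and gluing them produces $C$. By Mayer–Vietoris, the kernel of $H_1(C'\cup C'')\to H_1(C)$ is spanned by $\partial z'+\partial z''$. Hence:

$(*)$ A function $p$ is a potential on $C$ exactly when it extends, with $p(z')=p(z'')$, to potentials on $C'$ and $C''$.

Fix a set $O$ of ends of $C$. Let $U'\subset\widetilde N_C$ be the set of elements that are $(O\cup\{z'\})$-good on each of $C'$ and $C''$. Define $U''$ in the same way with $z''$.

Both sets lie in $\widetilde U_C(O)$. To see this, suppose a potential on $C$ has its minimum at $o\in O$, and extend it by $(*)$. If $p(o)\le p(z')$, then $o$ is a minimum before gluing. Otherwise both $z'$ and $z''$ are minima. In either case the element lies in neither $U'$ nor $U''$.

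For each $z\in Z_w$, exactly one of $z',z''$ belongs to $O(x,y)\sqcup O(y,x')$. Also $Q(\sum\xi_i)=\sum Q(\xi_i)\ge0$ by Lemma 2.1(b). Gluing all the circles in turn now proves the first assertion.

*Step 2: $\widetilde U_C(O)$ is the homotopy pushout of $U'\leftarrow U'\cap U''\to U''$.* There are three cases.

- Suppose $C$ has an end outside $O$; by symmetry, say it lies on $C'$. Then $U'$ and $\widetilde U_C(O)$ are weakly contractible. The inclusion $U'\cap U''\to U''$ is also a weak equivalence: its $C'$ factor is a map of weakly contractible spaces, and its $C''$ factor, if $C''\neq C'$, is the identity.

- Suppose all ends of $C$ are in $O$ and $C'\ne C''$. Let $B'$ and $B''$ be the open sets of elements with no potential on $C'$ and on $C''$, respectively. By $(*)$ their union is $\widetilde U_C(O)$. Their intersection is $U'\cap U''$. The inclusion $U'\subset B'$ is a weak equivalence, because $\widetilde U_{C''}(O)\subset\widetilde N_{C''}$ is one. The same holds for $U''\subset B''$.

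- Suppose all ends of $C$ are in $O$ and $C'=C''$. Let $B'$ consist of the elements that have either no potential on $C'$ or one with $p(z')>p(z'')$. Define $B''$ with the opposite inequality. Again these open sets have union $\widetilde U_C(O)$ and intersection $U'\cap U''$. We have $U'\subset B'$, and both are weakly contractible by Lemma 3.1 with $\ell=-\partial z''$. The same holds for $U''\subset B''$.

A union of two open sets is their homotopy pushout over their intersection. This proves the claim in all three cases.

*Step 3: all gluings.* The coend is the homotopy colimit of $E(x,y)\times E(y',x')$ over the pairs $y\le y'$ in $P_w$. The indexing poset is a product, over $z\in Z_w$, of copies of
$$(X,X)\leftarrow(X,1)\to(1,1).$$
These three entries add $\{z'\}$, $\{z',z''\}$ and $\{z''\}$, respectively, to $O=O(x,x')$. All maps in the diagram and in Step 2 are inclusions. So we may apply Step 2 to one circle at a time. This identifies the coend with $\prod_C\widetilde U_C(O)$, where $C$ now runs over the components of $\Sigma_{uv}$.

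*Step 4: the sum map $\widetilde U_C(O)\to U_C(O)$ is a weak equivalence.* If $C$ has an end outside $O$, both sides are weakly contractible. Suppose it does not. Let $C$ have $b$ ends, $r$ pieces and $k$ glued circles. Put
$$K=\Big\{\xi\in\bigoplus_i W(C_i):\sum_i\xi_i\in R(C)\Big\},\qquad L=\bigoplus_i\big(R(C_i)\oplus W_i^+\big),$$
using splittings $W(C_i)=R(C_i)\oplus W_i^+\oplus W_i^-$ as above.

By $(*)$, $K$ lies in $\bigoplus R(C_i)$, and it is parametrized by the functions on all $b+k$ circles modulo constants. Hence
$$\dim L/K=\Big(b+2k-r+\sum_i g(C_i)\Big)-(b+k-1)=g(C).$$
Scaling the $W_i^-$ coordinates to zero deformation retracts $\widetilde U_C(O)=\widetilde N_C\setminus K$ onto $L\setminus K\simeq(L/K)\setminus0$.

The sum map embeds $L/K$ in $W(C)/R(C)=W^+\oplus W^-$ as a subspace on which $Q\ge0$. This subspace meets $W^-$ trivially and has dimension $g(C)$. So it projects isomorphically onto $W^+$. The projection $U_C(O)\to W^+\setminus0$ is a homotopy equivalence, so the sum map is one too. ∎

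Thus $E$ is a topological category. Its objects are the standard generators, composition is addition, and the identities are $0$. We regard it as an $\infty$-category. Its full subcategory on the generators over $u$ is equivalent to the poset $P_u$.

## 4. The filtered spectrum

We use topological Hochschild homology as a functor from small idempotent-complete stable $\infty$-categories to spectra. Write $\mathrm{Sp}^\omega$ for the category of finite spectra. We need three standard facts [BGT13, BGT14].

- **(T1)** $\mathrm{THH}$ takes split-exact sequences to direct sums.
- **(T2)** There is a natural trace map $K\to\mathrm{THH}$ from algebraic $K$-theory. In particular an object $M$ has a class $[M]\in\pi_0\mathrm{THH}$, which is additive in cofibre sequences.
- **(T3)** $\mathrm{THH}$ is symmetric monoidal. In particular $\mathrm{THH}(\mathrm{Sp}^\omega)\simeq\mathbb S$, with generator $[\mathbb S]$.

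Let $E_{\le v}\subset E$ be the full subcategory of generators over states $u\le v$. For a generator $y$, write $\underline y=\Sigma^\infty_+E(-,y)$. Let
$$\mathcal M_v\subset\mathrm{Fun}(E_{\le v}^{\rm op},\mathrm{Sp})$$
be the thick subcategory generated by the $\underline y$ with $y\in P_v$. It consists of the left Kan extensions of presheaves of finite spectra on $P_v$. So restriction gives an equivalence $\mathcal M_v\simeq\mathrm{Fun}(P_v^{\rm op},\mathrm{Sp}^\omega)$.

Let $w<v$ and $x'\in P_v$. Proposition 3.2 says that the restriction of $\underline{x'}$ to $E_{\le w}$ is left Kan extended from $P_w$. Its values are finite by (3.1). Hence restriction of presheaves maps $\mathcal M_v$ into $\mathcal M_w$. These restriction functors form a strictly commuting cube.

Let $F_j\mathcal M_v$ consist of the objects that vanish on all generators with $q>j$. The restriction functors preserve these subcategories. By (3.3), $F_j\mathcal M_v$ corresponds to the presheaves on $P_v$ supported on the downward closed set $\{q\le j\}$. It is generated by the $\underline y$ with $y\in P_v$ and $q(y)\le j$.

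**Definition.** Let $V_u$ be the filtered spectrum with $F_jV_u=\mathrm{THH}(F_j\mathcal M_u)$. Define
$$\mathcal X(D)=\Sigma^{-n_-}\big(\text{total cofibre of the cube }V\big).$$
The maps of the cube go from $V_v$ to $V_u$ for $u\le v$.

For $x\in P_u$, let $\delta_x\in\mathcal M_u$ correspond to the presheaf on $P_u$ with value $\mathbb S$ at $x$ and zero elsewhere.

**Lemma 4.1.** The classes $[\delta_x]$ give an equivalence $\bigoplus_{x\in P_u}\mathbb S\{q(x)\}\simeq V_u$. In these bases, $\pi_0V_v\to\pi_0V_u$ is the transpose of the map that Bar-Natan's TQFT assigns to $\Sigma_{uv}$.

*Proof.* Let $I\subset P_u$ be downward closed, and let $x\in I$ be maximal. On presheaves supported on $I$, evaluation at $x$ has a fully faithful right adjoint $M\mapsto M\wedge\delta_x$. Its kernel consists of the presheaves supported on $I\setminus\{x\}$. This is a split-exact sequence. Induction using (T1) and (T3) proves the first assertion. By (T2), $[M]=\sum_x\chi(M(x))[\delta_x]$.

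Identify $\pi_0V_u$ with the dual of $A_{1,0}^{\otimes Z_u}$, taking $[\delta_x]$ to be the dual basis. Then $[\underline y]=\sum_{y'\le y}[\delta_{y'}]$ is a tensor product of functionals. The factor is $\varepsilon$ on a circle labelled $X$, and $a\mapsto\varepsilon(Xa)$ on a circle labelled $1$.

Pull this functional back by the TQFT map and evaluate it on $x\in P_u$. This caps off each component $C$ of $\Sigma_{uv}$ and places $d(C)$ dots on it. A handle acts by $2X-1$, so the value is
$$\prod_C\varepsilon\big(X^{d(C)}(2X-1)^{g(C)}\big).$$
Since $X^2=X$, a factor equals $1$ if $d(C)>0$ and $1-(-1)^{g(C)}$ if $d(C)=0$. By (3.1), the product is $\chi(E(x,y))$. This is also the coefficient of $[\delta_x]$ in the restriction of $[\underline y]$. The classes $[\underline y]$ form a basis, so the two maps agree. ∎

*Proof of Theorem A(1).* Filter the total cofibre by $|u|$. By Lemma 4.1, stage $i$ is obtained from stage $i-1$ by attaching one copy of $\Sigma^{i-n_-}\mathbb S\{q(x)\}$ for each generator $x$ with $|u|=i$. Attaching such an object means attaching a cell along a map into $F_{q(x)}$ of the previous stage. By induction we get a CW spectrum in which the cells with $q\le j$ form $F_j$. The cellular boundary is the signed sum of the edge maps of $\pi_0V$. By Lemma 4.1 its dual is the Bar-Natan differential. ∎

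The diagram $H\mathbb Z\wedge F_jV_u$ is concentrated in degree zero. It is therefore canonically the dual of the filtered Bar-Natan cube of abelian groups. So the cohomology of any subquotient $F_k\mathcal X/F_j\mathcal X$, with any coefficients, is that of the corresponding subquotient of $C_{BN}$. This identification respects filtrations by cube coordinates. Below, *cohomology* means any of these functors.

## 5. The associated graded

We recall the description of $\mathcal X^j_{Kh}$ from [LLS17, LLS20]. Let $P_v^j=\{x\in P_v:q(x)=j\}$. The Burnside category has finite sets as objects, matrices of finite sets as morphisms, and entrywise bijections as $2$-morphisms.

- **(K1)** A functor from the cube to the Burnside category is determined, up to natural isomorphism, by its values on vertices, edges and square faces.
- **(K2)** The Khovanov functor has vertex sets $P^j_v$. Its edge matrices have a point wherever the Khovanov edge map has coefficient $1$, and are empty elsewhere. The bijections on squares are forced unless the cobordism has a component of genus one. There they are given by the ladybug matching.
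- **(K3)** Send $v$ to the $K$-theory spectrum of finite sets over $P^j_v$ under disjoint union, with maps given by the Khovanov functor. The total cofibre, desuspended $n_-$ times, is equivalent to $\mathcal X^j_{Kh}(D)$. This is the construction of [HKK], and the equivalence is [LLS20, Theorem 3].

Let $E^j\subset E$ be the full subcategory of generators with $q=j$. By (3.2), in a nonempty mapping space of $E^j$ each component $C$ has $(g,d)=(0,1)$ or $(1,0)$. By (3.1), the mapping spaces of $E^j$ are thus equivalent to finite sets.

If $q(x)=q(x')=j$, then by (3.3) only pairs $y=y'\in P^j_w$ contribute to the coend in Proposition 3.2. So composition gives bijections
$$\coprod_{y\in P_w^j}\pi_0E(x,y)\times\pi_0E(y,x')\ \cong\ \pi_0E(x,x').$$
They are associative. Hence the sets $P_v^j$ and the matrices $\pi_0E(x,y)$ define a functor $\Phi^j$ from the cube to the Burnside category.

**Lemma 5.1.** $\Phi^j$ is naturally isomorphic to the Khovanov functor.

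*Proof.* On an edge all components have genus zero. An entry is a point exactly when $d(C)=1$ for every $C$, and this describes Khovanov's edge maps. By (K1) and (K2), it remains to check a square whose cobordism has a component $C$ of genus one.

Such a component has one incoming circle, labelled $1$, and one outgoing circle, labelled $X$. The two surgery arcs lie on opposite sides of the incoming circle, and their feet alternate. The feet cut the circle into arcs $e_1,e_2,e_3,e_4$, in cyclic order.

Walking along either surgery arc to the circle and turning right selects two opposite arcs, say $e_1$ and $e_3$. This is the *right pair* of [LS14a]. Each intermediate resolution has two circles, one containing $e_1$ and the other containing $e_3$. The ladybug matching pairs the labellings of the two intermediate resolutions that put $X$ on the same arc of the right pair.

In our numbering, turning right leads to the odd half-edges. Put $t_i=f(e_i)$. Then $W(C)$ is defined by $t_1+t_3=t_2+t_4$, and $R(C)$ consists of the constants. By (2.1),
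$$Q(f)=\tfrac12\big((t_1-t_3)^2-(t_2-t_4)^2\big).$$
So the two components of $N_C\setminus R(C)$ are distinguished by the sign of $t_1-t_3$.

Consider a composite $f+f'$ through an intermediate generator, whose circles $z_1$ and $z_X$ are labelled $1$ and $X$. The potential of $f$ has its unique minimum at the outgoing end $z_1$. So $f$ is larger on $z_X$ than on $z_1$. The potential of $f'$ has its unique minimum at the incoming end $z_X$. Incoming ends carry a minus sign, so $f'$ is also larger on $z_X$.

Hence $f+f'$ has $t_1>t_3$ exactly when $e_1$ lies on the circle labelled $X$. This is the ladybug matching. ∎

*Proof of Theorem A(2).* Let $\mathcal M^j_v$ be the thick subcategory of $\mathrm{Fun}((E^j_{\le v})^{\rm op},\mathrm{Sp})$ generated by the representables at $P^j_v$. It is equivalent to $\prod_{P^j_v}\mathrm{Sp}^\omega$. By the bijections above, these categories form a cube under restriction.

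Restriction to $E^j$ gives a map of cubes $F_j\mathcal M_v\to\mathcal M^j_v$, which sends $F_{j-1}\mathcal M_v$ to zero objects. We obtain a map of cubes
$$\mathrm{gr}_jV_v\to\mathrm{THH}(\mathcal M_v^j).$$
It takes the basis of Lemma 4.1 to a basis, so it is an equivalence.

Let $\mathcal B_v$ be the category of presheaves of spaces on $E^j_{\le v}$ that are finite coproducts of representables at $P^j_v$. Evaluation on $P_v^j$ identifies it with the category of finite sets over $P^j_v$. Under this identification, the restriction functors and their composition isomorphisms are those given by $\Phi^j$. By Lemma 5.1, the cube $K(\mathcal B_v,\sqcup)$ is the cube in (K3).

The functor $\Sigma^\infty_+\colon\mathcal B_v\to\mathcal M^j_v$ preserves finite coproducts and commutes with restriction. It gives maps of cubes
$$K(\mathcal B_v,\sqcup)\to K(\mathcal M_v^j)\to\mathrm{THH}(\mathcal M_v^j).$$
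By the Barratt–Priddy–Quillen theorem the source is $\bigoplus_{P^j_v}\mathbb S$. The composite takes its basis to the basis of the target, so it is an equivalence. Now take total cofibres and apply (K3). ∎

## 6. Invariance, cobordisms and duality

### Faces and disjoint unions

The part of $E$ over a face of the cube is the category $E$ of the corresponding partially smoothed diagram. Restricting presheaves to it identifies that face of $V$ with the cube of the smoothed diagram, up to the usual shift. Planar isotopies do not change $E$.

For disjoint diagrams there is an equivalence $E(D\sqcup D')\to E(D)\times E(D')$, given by restricting functions on edges. The external smash product of presheaves preserves representables. It therefore gives biexact functors
$$F_i\mathcal M_u\times F_k\mathcal M_{u'}\to F_{i+k}\mathcal M_{(u,u')},$$
natural in all four indices, which take $(\delta_x,\delta_{x'})$ to $\delta_{(x,x')}$. By (T3) and Lemma 4.1, they induce an equivalence of cubes $V_u\otimes V_{u'}\simeq V_{(u,u')}$.

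This proves the first statement of Theorem A(4). In particular, for a crossingless circle,
$$\mathcal X(D\sqcup\bigcirc)\simeq\mathcal X(D)\{1\}\oplus\mathcal X(D)\{-1\},\tag{6.1}$$
where the summands correspond to the labels $1$ and $X$.

### Reidemeister moves

We lift Bar-Natan's delooping and Gaussian elimination [BN07] to spectra. For a tangle diagram $T$ in a disc, let $[\![T]\!]$ be its formal complex [BN05]. We use dotted cobordisms over $\mathbb Z[h]$ with $X^2=hX$, and degree-preserving morphisms. We need the following standard facts.

- A circle is isomorphic to $\varnothing\{1\}\oplus\varnothing\{-1\}$.
- Let $a,b$ be crossingless tangles without circles. A nonzero morphism $a\{k\}\to b\{l\}$ has $l\ge k$. If $l=k$, then $a=b$ and the morphism is an integer multiple of the identity.
- Reidemeister moves give homotopy equivalences of formal complexes.

We suppress overall grading shifts.

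**Proposition 6.1.** Suppose $[\![T]\!]$ is homotopy equivalent to a single crossingless tangle $a_0$ without circles. Let $T'$ be a tangle in the complementary disc. Then there is a filtered equivalence $\mathcal X(T\cup T')\to\mathcal X(a_0\cup T')$. On cohomology it is induced by a homotopy equivalence $a_0\to[\![T]\!]$.

*Proof.* We first simplify the formal complex. Remove all circles from $[\![T]\!]$ by delooping. Modulo the ideal of morphisms that raise the shift, it becomes a direct sum of bounded complexes of finitely generated free abelian groups, one for each $a\{k\}$. Their total homology is $\mathbb Z$. After an integral change of basis, their sum consists of one copy of $\mathbb Z$ and copies of $\mathbb Z\xrightarrow{1}\mathbb Z$. So successive Gaussian eliminations reduce $[\![T]\!]$ to $a_0$.

Now filter $Y=\mathcal X(T\cup T')$ by the sum of the cube coordinates belonging to $T$. This gives a finite tower $\cdots\to Y_{i-1}\to Y_i\to\cdots$ of filtered spectra. Its layers $L_i=\Sigma^{-i}(Y_i/Y_{i-1})$ form a chain complex in the homotopy category. By (6.1), each layer is a sum of objects $\mathcal X(a\cup T')\{k\}$, one for each summand $a\{k\}$ of the formal complex.

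Applying cohomology to the complex of layers gives the same result as applying the additive functor $a\mapsto H^*(C_{BN}(a\cup T'))$ to the formal complex. We lift each simplification while preserving this property. Integral changes of basis lift to automorphisms of the layers.

Consider one Gaussian elimination. It corresponds to summands $A\subset L_i$ and $B\subset L_{i-1}$. The component $A\to B$ of the differential is an isomorphism on the integral cohomology of each $F_j$. These spectra are finite, so this component is an equivalence.

The inclusion of $A$ is a map $\Sigma^{i-1}A\to\mathrm{fib}(Y_{i-1}\to Y_i)$. Equivalently, it is a map to $Y_\bullet$ from the tower that is $\Sigma^{i-1}A$ at position $i-1$ and zero elsewhere. Let $Y'_\bullet$ be the cofibre. The source tower is eventually zero, so $Y\to Y'$ is an equivalence.

The complex of layers of $Y'$ is the quotient of that of $Y$ by the split subcomplex $A\to d(A)$. Its terms are the old ones with $A$ and $B$ removed. Its differential and the quotient map are given by the Gaussian elimination formulas. Additive functors preserve these formulas, so the stated property persists.

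We end with a tower whose only layer is $\mathcal X(a_0\cup T')$. The composite map of towers and the algebraic homotopy equivalence induce the same map on the first pages of the cohomology spectral sequences. The second pages are concentrated in one column. Hence the two maps agree on cohomology. ∎

*Proof of Theorem A(3).* Proposition 6.1 covers the first and second Reidemeister moves. The third move replaces a three-crossing braid $\gamma$ by an equivalent braid $\gamma'$. Following [LS14a], we factor it as
$$\gamma\ \to\ \gamma\gamma'^{-1}\gamma'\ \to\ \gamma'.$$
The first step consists of three second moves. The second step is Proposition 6.1 for the trivial braid $\gamma\gamma'^{-1}$. This proves invariance.

For the tangles in these moves, the degree-zero endomorphisms of the formal complex up to homotopy form the ring $\mathbb Z$. For braids this follows by composing with the inverse braid. Homotopy equivalences are thus unique up to sign, as in [BN05, §8]. So our equivalences induce the usual maps on cohomology, up to sign.

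For a birth, use the inclusion of the $X$ summand in (6.1). For a death, use the projection to the $1$ summand. For a saddle, regard $D$ and $D'$ as the $1$- and $0$-smoothings of an extra crossing, and use the map between these two faces of the cube. These maps have filtration degree $-\chi(S)$. By Lemma 4.1 they induce the usual maps of the reversed moves. Define $f_S$ by composition. ∎

### Duality

*End of the proof of Theorem A(4).* We use the argument given for $\mathcal X_{Kh}$ in [LLS20]. Bending the identity cobordism gives a cobordism from $D\sqcup\bar D$ to the empty diagram, with Euler characteristic zero. It induces a filtered map
$$\mathcal X(D)\otimes\mathcal X(\bar D)\to\mathbb S\{0\}.$$
By part 1, $\mathcal X(\bar D)$ is dualizable, so there is an adjoint map $\mathcal X(D)\to\mathcal X(\bar D)^\vee$.

Composing the bent cobordism with the oppositely bent one in a zigzag gives a cobordism isotopic to the identity. Khovanov homology is functorial up to sign [BN05]. So over any field, the induced element of $Kh(D)\otimes Kh(\bar D)$ is nondegenerate. The adjoint map is therefore an isomorphism on the cohomology of each $\mathrm{gr}_j$ over every field. Hence it is a filtered equivalence.

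Finally, $F_j(Y^\vee)$ is the spectrum of filtered maps $Y\to\mathbb S\{-j\}$. This is the Spanier–Whitehead dual of $Y/F_{-j-1}Y$. ∎

### The underlying spectrum

*Proof of Theorem A(5).* Forget the filtration. Bar-Natan homology is free on the canonical classes $\alpha_o$, one for each orientation $o$ of the link; see [Sa, §2.1]. Multiplication by $X$ at a point $p$ of $D$ acts on $\alpha_o$ by $1$ or by $0$, according to the direction of $o$ at $p$.

This operator is induced by a self-map $e_p$ of $\mathcal X(D)$. To define it, split off a small circle at $p$ by a saddle, and project to the $X$ summand of (6.1). Choose one point on each link component. A suitable composite of maps $e_p$ and $1-e_p$ then induces the projection onto $\mathbb Z\alpha_o$.

The mapping telescope of this composite is bounded below and has the homology of a sphere, so it is a sphere. The map from $\mathcal X(D)$ to the sum of these telescopes is a homology isomorphism. Thus $\mathcal X(D)$ is a wedge of spheres.

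So is $\mathcal X_{BN}(D)$, by [Sa, Theorem 2]. Hence there is a cellular homotopy equivalence $f\colon\mathcal X(D)\to\mathcal X_{BN}(D)$ inducing the identity on Bar-Natan homology. Since the homology is free, $f$ is chain homotopic to the identity on cellular chains.

For a CW spectrum $Y$, the group $\pi_{k+1}(Y^{(k+1)},Y^{(k)})$ is the group of cellular $(k+1)$-chains. So any chain homotopy starting at $f$ is realized, cell by cell, by a cellular homotopy. The end of that homotopy is the required map. ∎

## 7. Lee's deformation

*Proof of Theorem B.* Write $h^2+4t=m^2$. Let $j$ run over the integers with the parity of the quantum degrees of $D$. Let $\iota\colon F_jY\to F_{j+2}Y$ denote the structure maps of a filtered spectrum $Y$, and let $\tau\colon M\{j+2\}\to M\{j\}$ be the canonical map. Define an exact functor by
$$T_mY=\mathrm{cofib}\Big(\bigoplus_j(F_jY)\{j+2\}\xrightarrow{\ \iota-m\tau\ }\bigoplus_j(F_jY)\{j\}\Big).$$
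The map $\tau$ is zero on associated graded objects. Hence $\mathrm{gr}_jT_mY\simeq F_jY/F_{j-2}Y$.

It follows that the summand $j=k$ gives an equivalence $\mathbb S\{k\}\simeq T_m(\mathbb S\{k\})$. In $\pi_0$ of the latter, the generator of the summand $k+2$ equals $m$ times the generator of the summand $k$. Thus $T_m$ takes $\tau\colon\mathbb S\{k+2\}\to\mathbb S\{k\}$ to $m\tau$.

So the cube $T_mV$ has the same vertices as $V$. Its edge matrices are obtained by multiplying by $m$ each entry that changes $q$ by $2$. These are the transposed edge matrices of $C_{m,0}(D)$.

The number $r=(h-m)/2$ is an integer, and $X\mapsto X-r$ is an isomorphism of filtered Frobenius algebras $A_{m,0}\to A_{h,t}$; compare [MTV]. It is the identity on associated graded algebras. We may therefore use the duals of the standard generators of $C_{h,t}(D)$ as filtered bases of the vertices of $T_mV$.

The proof of Theorem A(1) now gives the required CW structure on $T_m\mathcal X(D)$. Part 2 follows from the formula for $\mathrm{gr}_jT_m$.

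The functor $T_m$ is exact and commutes with shifts. So it carries the face identifications and the splitting (6.1) for $V$ to those for $T_mV$. The proof of part 3 then applies to $T_mV$, with the formal variable of §6 specialized to $m$ instead of $1$. ∎

## 8. Concordance invariants

Let $K$ be a knot and $\mathcal X=\mathcal X(K)$. The underlying spectrum is $\mathbb S\vee\mathbb S$, so $\pi^0(\mathcal X)=H^0(\mathcal X;\mathbb Z)$. Let $\alpha\in\pi^0(\mathcal X)$ be the canonical class of the given orientation. With $j$ odd, define
$$\bar s(K)=1+\max\{j:\ \alpha\text{ lifts to }\pi^0(\mathcal X/F_{j-2}\mathcal X)\},$$
$$\hat s(K)=1+\min\{j:\ \pi_0(F_j\mathcal X)\to H_0(\mathcal X;\mathbb F_2)\text{ is nonzero}\}.$$
The first is Sano's definition.

We compare these with Rasmussen's invariants $s^{\mathbb F}$ [Ra] and with the refinements $s^\theta_+$ of [LS14b]. Let $\theta$ be a stable mod $2$ cohomology operation of positive degree. Call $j$ *$\theta$-full* if there are two classes in $H^0(F^jC_{BN};\mathbb F_2)$ whose images form a basis of $H^0(C_{BN};\mathbb F_2)$ and whose images in $Kh^{0,j}(K;\mathbb F_2)$ lie in the image of $\theta$. Then $s^\theta_+(K)$ is $3$ plus the largest $\theta$-full $j$.

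**Theorem C.**

1. $\bar s$ and $\hat s$ are concordance invariants, and $|\bar s(K)|,\ |\hat s(K)|\le2g_4(K)$.
2. $\bar s\le s^{\mathbb F}$ for every field $\mathbb F$. If $K$ is positive, then $\bar s(K)=2g_4(K)=2g(K)$.
3. $\hat s\ge s_+^\theta$ for every $\theta$. In particular $\hat s(9_{42})=2$, whereas $s^{\mathbb Q}(9_{42})=s^{\mathbb F_2}(9_{42})=0$.

*Proof.* The arguments for $\bar s$ are those of [Sa, §8.3]; Theorem A supplies their hypotheses.

1. Let $S$ be a connected cobordism of genus $g$ from $K$ to $K'$. Its map on Bar-Natan homology takes canonical classes to the corresponding canonical classes, up to sign [Sa20, Proposition 3.4]. By Theorem A(3), $f_S$ is thus an equivalence of underlying spectra with $f_S^*\alpha'=\pm\alpha$. It maps $F_j$ to $F_{j+2g}$. Hence
$$\bar s(K)\ge\bar s(K')-2g,\qquad \hat s(K')\le\hat s(K)+2g.$$
Reversing $S$ gives the same inequalities with $K$ and $K'$ exchanged. Both invariants vanish on the unknot.

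2. A lift of $\alpha$ in cohomotopy gives a lift in cohomology. Since $s^{\mathbb F}-1$ is the filtration level of $\alpha$ over $\mathbb F$, we get $\bar s\le s^{\mathbb F}$. Suppose Seifert's algorithm on a positive diagram gives a surface of genus $g'$. Every generator of that diagram has $q\ge2g'-1$. So
$$\bar s(K)\ge2g'\ge2g(K)\ge2g_4(K)\ge\bar s(K).$$

3. Let $j$ be $\theta$-full, and let $a\in H^0(\mathcal X/F_{j-2}\mathcal X;\mathbb F_2)$ be either of the two classes. Take any map $\varphi\colon\mathbb S\to F_j\mathcal X$. The pullback of $a$ along $\varphi$ factors through its restriction to $\mathrm{gr}_j\mathcal X\simeq\mathcal X^j_{Kh}$. That restriction lies in the image of $\theta$, and $\theta$ vanishes on $H^*(\mathbb S;\mathbb F_2)$. So the pullback is zero.

   The two classes span $H^0(\mathcal X;\mathbb F_2)$, so $\varphi$ is zero in $H_0(\mathcal X;\mathbb F_2)$. Hence $\hat s(K)\ge j+3$.

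   Finally, take $9_{42}$ with the chirality of [LS14b]. It has $s^{\mathbb Q}=s^{\mathbb F_2}=0$, $s_+^{\mathrm{Sq}^2}=2$ and $g_4=1$ [LS14b, §5; LLS20]. Together with part 1, this gives $\hat s(9_{42})=2$. ∎
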